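# Random-Matrix Superposition Coding: No Finite-Letter Han–Kobayashi Bound Is Tight for Scalar Gaussian Interference Channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k$, a scalar two-user Gaussian interference channel with weak interference is exhibited whose sum capacity exceeds the $k$-letter Han–Kobayashi sum rate, even with arbitrary input distributions, coded time sharing, and power control. As one cross gain tends to one, Cramér's decomposition theorem forces every good input of fixed dimension to become Gaussian. This yields a bound on the slope of the sum rate that does not depend on $k$. The bound is then exceeded by superposition coding in which each code symbol is a large random matrix. The spectra of these matrices are skewed, yet they add up to the semicircle law at one receiver, which is possible because Cramér's theorem fails in free probability.

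## I. Introduction

The Han–Kobayashi scheme [2]–[4] has been the benchmark for the two-user interference channel since 1981. It comes within half a bit per real dimension of the Gaussian capacity region [5]. Maximum likelihood decoding of its random code ensemble does not improve it [6]. Wang, Kim, Chen, Park, and Şaşoğlu [1] showed that point-to-point encoders and decoders suffice to attain its rates. The remaining issue is whether these rates are the best possible.

For some discrete channels they are not: Nair, Xia, and Yazdanpanah [7] obtained higher rates by applying the scheme to pairs of channel uses. Applied to super-symbols of length $k$, the scheme approaches capacity as $k\to\infty$ [8]. One may therefore still hope that a fixed $k$ suffices for the scalar Gaussian channel, which has only four parameters.

Earlier work on that channel concerns the optimality of Gaussian inputs. Nair and Ng [9] proved that super-symbols do not help when the inputs are Gaussian. Abbe and Zheng [10] and Liu [11] found improvements by non-Gaussian inputs in the absence of power control. Very recently, Wydaeghe [12] found a channel on which non-Gaussian inputs beat Gaussian ones even with power control. His scheme is itself a single-letter Han–Kobayashi scheme, so it does not decide whether the inner bound is tight. An uncomputability result has also been announced for Gaussian networks [13]; our concern is the scalar two-user family.

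We show that no fixed $k$ suffices for this family. The proof compares two orders of limits. If the dimension is fixed and one cross gain tends to one, the output at the corresponding receiver must become Gaussian. By Cramér's theorem [14], so must both inputs. If instead the dimension grows first, unitarily invariant random matrices can serve as inputs. Their spectra add by free convolution, for which Bercovici and Voiculescu [15] showed that Cramér's theorem is false.

Two further ingredients are borrowed. The division of time into three transmission modes follows Wydaeghe's example [12]. The use of opposite skews to raise the entropy of a sum is due to Liu [11], who also pointed out a connection with the stability of Cramér's theorem. Our contributions are the converse for all finite-letter inputs and the use of free probability to exceed it.

Section II defines the problem and states the main theorem. Section III bounds every scheme with a fixed number of letters. Section IV constructs the random-matrix scheme, and Section V concludes. Technical proofs appear in the appendices.

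Logarithms are natural. For a random vector in $\mathbb R^d$, we write $h(\cdot)$ for its differential entropy **minus** $(d/2)\log(2\pi e)$, so that $h(\mathrm N(0,sI))=(d/2)\log s$. We write $J(\cdot)$ for the trace of the Fisher information matrix and $\mathcal W_2$ for the quadratic Wasserstein distance. The symbols $Z,Z'$ denote standard Gaussian vectors independent of everything else.

## II. Two-User Gaussian Interference Channels

Consider the real memoryless channel
$$
Y_1=X+aW+Z_1,\qquad Y_2=bX+W+Z_2,
$$
with $\mathrm N(0,1)$ noise, cross gains $a,b\in(0,1)$, and average power constraints $P_1$ on $X$ and $P_2$ on $W$. Achievable rates and the sum capacity $C_{\rm sum}(a)$ are defined as in [4].

A *$k$-letter input* consists of a time-sharing variable $Q$ and two pairs $(U,X)$ and $(V,W)$ that are conditionally independent given $Q$. Here $X,W\in\mathbb R^k$ satisfy $\mathsf E|X|^2\le kP_1$ and $\mathsf E|W|^2\le kP_2$. The variables $Q,U,V$ take values in arbitrary standard Borel spaces. Define
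$$
\begin{aligned}
T_1&=I(X,V;Y_1|Q)+I(W;Y_2|U,V,Q),\\
T_2&=I(W,U;Y_2|Q)+I(X;Y_1|U,V,Q),\\
T_3&=I(X,V;Y_1|U,Q)+I(W,U;Y_2|V,Q),\\
T_4&=I(X;Y_1|V,Q)+I(W;Y_2|U,Q).
\end{aligned}
$$
The *$k$-letter Han–Kobayashi sum rate* is
$$
H_k(a)=\frac1k\sup\min\{T_1,T_2,T_3,T_4\},
$$
where the supremum is over all $k$-letter inputs.

Each $T_i$ bounds $k(R_1+R_2)$ in the Han–Kobayashi region [3]. Conversely, the minimum is attained by recovering the common messages jointly at both receivers and then recovering the private messages. Thus $H_k(a)\le C_{\rm sum}(a)$.

Let
$$
c(a)=\tfrac12\log(1+P_1+a^2P_2).
$$

**Theorem 1.** Fix $b\in(0,1)$, let $P_1$ be sufficiently large, and let $P_2=P_1^{7/10}$. There are constants $\sigma_0$ and $\sigma_1$, depending only on $b$ and $P_1$, such that for every $k$,
$$
\limsup_{a\uparrow1}\frac{H_k(a)-c(a)}{\log(1/a)}
\le\sigma_0<\sigma_1\le
\liminf_{a\uparrow1}\frac{C_{\rm sum}(a)-c(a)}{\log(1/a)}.
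$$
In particular, for every $k$ there is an $a_k<1$ such that $H_k(a)<C_{\rm sum}(a)$ for all $a\in(a_k,1)$.

The theorem follows from Propositions 1 and 2 below. Throughout their proofs we set
$$
P_1=t^{10},\quad P_2=t^7,\quad s_1=1+P_1+P_2,\quad s_2=1+b^2P_1+P_2,\quad \ell=\log(1/a),
$$
$$
L=\log(1/b^2),\quad N=1/b^2-1,\quad \gamma=N/L,\quad \Lambda=L-\log\gamma,\quad v=P_2/\gamma .
$$
Since $L<e^L-1<Le^L$, we have $\gamma>1$ and $\Lambda>0$. We also set
$$
\tau_0=1+\frac1L\log\frac{s_2}{s_1}
=\frac1L\log\Big(1+\frac{N(1+P_2)}{s_1}\Big)
=(\gamma+o(1))\frac{P_2}{P_1}. \tag{1}
$$
Here and below, $o(1)$ refers to $t\to\infty$ with $b$ fixed, and never depends on $k$.

When $Q$ is constant, expanding the mutual informations gives
$$
\begin{aligned}
T_1&=h(Y_1)-\delta+G,\\
T_2-T_1&=h(Y_2)-h(Y_1)+h(Y_1|U,V)-h(Y_2|U,V),\\
T_3-T_1&=h(Y_1|U)-h(Y_1)+h(Y_2|V)-h(Y_2|U,V),\\
T_4-T_1&=I(V;Y_2|U)-I(V;Y_1),
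\end{aligned}\tag{2}
$$
where
$$
\delta=I(X;W|Y_2,U,V),\qquad G=h(W+Z|V)-h(aW+Z|V).
$$
By the I-MMSE formula [23] and the bound $\operatorname{mmse}(W|rW+Z)\le k/r^2$,
$$
G=\int_a^1 r\operatorname{mmse}(W|rW+Z,V)\,dr\in[0,k\ell]. \tag{3}
$$

## III. Han–Kobayashi Coding With a Fixed Number of Letters

### A. Inputs Without Time Sharing

Consider independent pairs $(U,X)$ and $(V,W)$, where $X,W\in\mathbb R^k$ have zero means and finite second moments. We impose no power constraint in this subsection. Let $D$ be the relative entropy of $Y_1$ with respect to $\mathrm N(0,e^{2c(a)}I)$. Then
$$
h(Y_1)=kc(a)-D-\tfrac12e^{-2c(a)}\big[(kP_1-\mathsf E|X|^2)+a^2(kP_2-\mathsf E|W|^2)\big]. \tag{4}
$$

By (2) and (3), a competitive input must have small $D$ and $\delta$ when $a$ is near one. The following lemma shows that the bounds $T_2$ and $T_3$ then limit the gain $G$. It is proved in Appendix A.

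**Lemma 1.** For all sufficiently large $t$, there are constants $u,w>0$, $\xi\in\mathbb R$, and
$$
\sigma_0=\tau_0-\frac{\gamma+\gamma^2(1+\Lambda)+o(1)}{P_1}>0, \tag{5}
$$
depending only on $b$ and $t$, with the following property. Let
$$
F=\frac G\ell+2w\big[(T_2-T_1)+u(T_3-T_1)\big]-\xi(\mathsf E|W|^2-kP_2).
$$
For every fixed $k$, and every sequence of inputs and gains with $a\uparrow1$ and $D+\delta\to0$, we have $\limsup F\le k\sigma_0$.

### B. General Inputs

**Proposition 1.** For all sufficiently large $t$ and every $k$,
$$
\limsup_{a\uparrow1}\frac{H_k(a)-c(a)}{\ell}\le\sigma_0 .
$$

*Proof.* Constants in this proof may depend on $b,t,k$, and we take $a\ge1/2$.

We first make Lemma 1 uniform. The Gaussian maximum entropy bound gives
$$
D\ge\frac k2(r-1-\log r),\qquad r=\frac{\mathsf E|Y_1|^2}{ke^{2c(a)}}.
$$
Hence $\mathsf E|X|^2+\mathsf E|W|^2=O(1+D)$. Since $T_1\ge0$ and $T_2,T_3=O(\mathsf E|X|^2+\mathsf E|W|^2)$, it follows that $F\le O(1+D)$.

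Fix $\eta>0$. By Lemma 1, $F\le k\sigma_0+\eta$ whenever $1-a$ and $D+\delta$ are small enough. Combining the two bounds, there is an $M$ such that
$$
F\le k\sigma_0+\eta+M(D+\delta) \tag{6}
$$
for all inputs of Section III-A and all $a$ sufficiently close to one.

Now take a $k$-letter input with $R=\min_iT_i/k\ge c(a)$; all other inputs satisfy the claim trivially. Subtracting conditional means given $Q$ changes no $T_i$ and does not increase the powers. We may therefore apply Section III-A to each value of $Q$. Denote averages over $Q$ by a bar.

By (2)–(4) and the power constraints,
$$
kc(a)\le kR\le T_1\le kc(a)+\bar G\le kc(a)+k\ell .
$$
The same relations show that $\bar D$, $\bar\delta$, and $kP_2-\mathsf E|W|^2$ are all $O(\ell)$. Moreover, $T_2-T_1\ge-k\ell$ and $T_3-T_1\ge-k\ell$. Averaging (6) now yields
$$
\frac{k(R-c(a))}{\ell}\le\frac{\bar G}{\ell}\le\bar F+O(\ell)\le k\sigma_0+\eta+O(\ell),
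$$
uniformly over the input. Let $a\uparrow1$ and then $\eta\downarrow0$. ∎

## IV. Random-Matrix Superposition Coding

### A. Skewed Spectra

Let $\nu$ be a compactly supported probability law on $\mathbb R$. Its *R-transform* $R_\nu$ is defined by requiring $1/z+R_\nu(z)$ to invert the Cauchy transform $\zeta\mapsto\int(\zeta-x)^{-1}d\nu(x)$ near infinity. R-transforms add under free convolution. In our normalization, the *free entropy* of $\nu$ is
$$
\chi(\nu)=\iint\log|x-y|\,d\nu(x)\,d\nu(y)+\tfrac14 .
$$
The semicircle law of variance $s$ has R-transform $sz$ and free entropy $\frac12\log s$. See [19] for background.

We use the laws whose R-transform has one more term. Their existence is a case of the phenomenon discovered in [15]. Appendix B gives a direct construction and proves the following lemma.

**Lemma 2.** There is an $\varepsilon_0>0$ with the following property. Call $(s,\kappa)$ *admissible* if $s>0$ and $|\kappa|<\varepsilon_0s^{3/2}$. For each admissible pair, $sz+\kappa z^2$ is the R-transform of a compactly supported law $\nu(s,\kappa)$ with mean zero and variance $s$. It satisfies
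$$
\chi(\nu(s,\kappa))=\tfrac12\log s-\Psi(\kappa s^{-3/2}),\qquad
\frac{\partial}{\partial s}\chi(\nu(s,\kappa))=\frac{\Phi(\kappa s^{-3/2})}{2s}, \tag{7}
$$
where $\Phi$ and $\Psi$ are even analytic functions, $\Psi(0)=0$, and
$$
\Phi(\varepsilon)=1+3\varepsilon\Psi'(\varepsilon)=1+\varepsilon^2+O(\varepsilon^4).
$$

Adding Gaussian noise of variance $P$ to a random vector raises twice its entropy by at most $P$ times its Fisher information. This inequality is the key step in the converse. The next lemma says that skewed spectra violate it. It is a free analogue of Liu's third-moment argument [11, Sec. II].

**Lemma 3.** There are $\varepsilon\in(0,\varepsilon_0)$ and $x\in(0,1)$ such that
$$
I_0:=\log(1+x)+2\Psi(\varepsilon)-2\Psi\Big(\varepsilon\,\frac{1-x^{3/2}}{(1+x)^{3/2}}\Big)
>J_0:=x\Phi(\varepsilon)>0 .
$$

*Proof.* Fix a small $\varepsilon>0$, so that $\Psi'(\varepsilon)>0$. As $x\downarrow0$,
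$$
I_0=x+2\varepsilon\Psi'(\varepsilon)\big(\tfrac32x+x^{3/2}\big)+O(x^2)
=J_0+2\varepsilon\Psi'(\varepsilon)x^{3/2}+O(x^2).\qquad∎
$$

### B. Matrix Symbols

Let $n=m^2$. Identify $\mathbb R^n$ isometrically with the space of $m\times m$ Hermitian matrices under the inner product $\operatorname{tr}(MM')$. One matrix is thus sent in $n$ uses of the scalar channel, and the noise becomes a matrix from the Gaussian unitary ensemble. By the *spectrum* of $M$ we mean the empirical eigenvalue distribution of $M/\sqrt m$.

For an admissible pair $(s,\kappa)$, choose uniformly bounded diagonal matrices $\Delta_m$ whose empirical eigenvalue distributions converge to $\nu(s,\kappa)$. After a shift and a rescaling, we may assume $\operatorname{tr}\Delta_m=0$ and $\operatorname{tr}\Delta_m^2=ms$. A *layer of type $(s,\kappa)$* is the random matrix $\sqrt m\,O\Delta_mO^*$, where $O$ is a Haar unitary matrix. It has mean zero and energy exactly $ns$.

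**Lemma 4.** Let $M_1,\dots,M_j$ be independent layers of types $(p_i,\kappa_i)$, and let $Y=\sum_ig_iM_i+Z$ with fixed real $g_i$. Then
$$
\lim_{m\to\infty}\frac{h(Y)}n=\chi\Big(\nu\Big(1+\sum_ig_i^2p_i,\ \sum_ig_i^3\kappa_i\Big)\Big).
$$

The pair on the right is admissible because $s\mapsto s^{3/2}$ is superadditive. The proof of the lemma is in Appendix C.

### C. The Coding Scheme

Fix $\varepsilon$ and $x$ as in Lemma 3, and choose absolute constants $\beta_0,\beta$ with $J_0/I_0<\beta_0<\beta<1$. Set
$$
K=\frac{P_2}{x},\qquad
\tau=\tau_0-\frac{\gamma+\gamma^2\beta\Lambda}{P_1},\qquad
\lambda=\frac{\beta_0\Lambda\tau}{J_0}.
$$
The senders transmit $X=U+X'$ and $W=V+W'$. The time-sharing variable selects one of three modes. In each mode the four layers are independent, with the types in Table I, where $0$ denotes an absent layer.

**Table I.** Layer types in the three modes.

| Mode | Probability | $U$ | $X'$ | $V$ | $W'$ |
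|---|---|---|---|---|---|
| 1 | $1-\tau-\lambda$ | $0$ | $(P_1,0)$ | $(P_2,0)$ | $0$ |
| 2 | $\tau$ | $(P_1,0)$ | $0$ | $(P_2-v,0)$ | $(v,0)$ |
| 3 | $\lambda$ | $(P_1-K,\ \varepsilon K^{3/2}-a^3\varepsilon P_2^{3/2})$ | $(K,-\varepsilon K^{3/2})$ | $(P_2,\varepsilon P_2^{3/2})$ | $0$ |

For large $t$, the probabilities are positive and all types are admissible, since $K/P_1\to0$. The power constraints hold in every mode.

Mode 2 produces the gain $G$ but lowers $T_2$ and $T_3$. Mode 1 restores $T_2$. Mode 3 restores $T_3$, at a lower cost in $T_2$ than the converse permits for inputs of fixed dimension.

**Proposition 2.** For all sufficiently large $t$,
$$
\liminf_{a\uparrow1}\frac{C_{\rm sum}(a)-c(a)}{\ell}\ge\sigma_1:=\frac{\tau v}{1+v}
=\tau_0-\frac{\gamma+\gamma^2(1+\beta\Lambda)+o(1)}{P_1}. \tag{8}
$$

*Proof.* Let $T_i^{(q)}$ be the limit of $T_i/n$ in mode $q$ as $m\to\infty$, and let $T_i^*$ be its average over the modes. By Lemmas 2 and 4, these limits exist and are continuous in $a\in(0,1]$.

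In every mode, the parameters $\kappa$ cancel exactly at receiver 1, so $h(Y_1)/n\to c(a)$. Also $\delta=0$, because $W=V$ or $X=U$. Hence (2) gives
$$
T_1^*=c(a)+\frac\tau2\log\frac{1+v}{1+a^2v}. \tag{9}
$$
We show that the other three bounds are strictly larger at $a=1$.

*Modes 1 and 2.* All spectra are semicircular, so (2) and (7) give
$$
\begin{aligned}
2(T_2^{(1)}-T_1^{(1)})&=L\tau_0-\log\Big(1+\frac N{1+P_1}\Big)\ge L\tau_0-\frac N{P_1},\\
2(T_3^{(1)}-T_1^{(1)})&=0,\\
2(T_2^{(2)}-T_1^{(2)})&=L\tau_0-L,\\
2(T_3^{(2)}-T_1^{(2)})&=\log\frac{(1+P_2)(1+b^2P_1+v)}{s_1(1+v)}=-\Lambda+o(1).
\end{aligned}
$$

*Mode 3.* The entropies $h(Y_2)$, $h(Y_2|V)$, and $h(Y_1|V)$ involve a variance of order $P_1$ and a parameter $\kappa=O(P_2^{3/2})$. Their $\Psi$ terms are therefore $O(P_2^3/P_1^3)=O(t^{-9})$, which is $o(1/P_2)$. The second formula in (7) gives
$$
\begin{aligned}
2(T_2^{(3)}-T_1^{(3)})
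&=L\tau_0-\int_{K+1}^{K+1+N}\Phi\big(\varepsilon(K/s)^{3/2}\big)\frac{ds}{s}+O(t^{-9})\\
&=L\tau_0-\frac{N(J_0+o(1))}{P_2}.
\end{aligned}
$$
The entropy $h(Y_1|U)$ corresponds to the pair $(1+K+P_2,\ \varepsilon P_2^{3/2}-\varepsilon K^{3/2})$. The entropy $h(Y_2|U,V)$ corresponds to $(1+b^2K,\ -b^3\varepsilon K^{3/2})$. The first formula in (7) thus gives
$$
2(T_3^{(3)}-T_1^{(3)})=I_0+o(1).
$$

*Averages.* Using (1) and the definitions of $\tau$ and $\lambda$, we obtain for large $t$
$$
2(T_3^*-T_1^*)=\tau\Lambda\Big(\frac{\beta_0I_0}{J_0}-1+o(1)\Big)>0
$$
and
$$
\begin{aligned}
2(T_2^*-T_1^*)&\ge L(\tau_0-\tau)-\frac N{P_1}-\frac{\lambda N(J_0+o(1))}{P_2}\\
&=\frac{N\gamma\Lambda(\beta-\beta_0+o(1))}{P_1}>0 .
\end{aligned}
$$

*The fourth bound.* In modes 1 and 3 we use $I(V;Y_2|U)\ge I(V;Y_2)$ to get
$$
2(T_4^{(q)}-T_1^{(q)})\ge\log\Big(1+\frac{P_2}{1+b^2P_1}\Big)-\log\Big(1+\frac{P_2}{1+P_1}\Big)-O(t^{-9}).
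$$
The right side is $(N+o(1))t^{-3}>0$. In mode 2, $I(V;Y_2|U)=I(V;W+Z)\ge I(V;Y_1)$ by data processing. Hence $T_4^*>T_1^*$.

By continuity, $\min_iT_i^*=T_1^*$ for all $a$ near one. For each such $a$,
$$
C_{\rm sum}(a)\ge\liminf_{m\to\infty}H_{m^2}(a)\ge T_1^* .
$$
The inequality in (8) now follows from (9). The expansion of $\sigma_1$ follows from $\tau/(1+v)=(\gamma^2+o(1))/P_1$. ∎

Comparing (5) with (8), we find
$$
\sigma_1-\sigma_0=\frac{\gamma^2\Lambda(1-\beta)+o(1)}{P_1}>0
$$
for large $t$. This proves Theorem 1.

## V. Concluding Remarks

The super-symbol length that Han–Kobayashi coding needs in order to reach the sum capacity is unbounded over scalar Gaussian channels. It is unbounded even when both powers and one cross gain are held fixed. The same conclusion holds for the complex channel, since with real gains one complex channel use is two real ones.

The gap we obtain is small, and the channel depends on $k$. We do not know whether one scalar channel defeats every $k$ at once. Our argument also uses both cross links, so it does not settle the one-sided channel.

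Lemma 4 extends, with the same proof, to arbitrary compactly supported spectra. The Han–Kobayashi bound evaluated with free convolution and free entropy is therefore an inner bound for the classical Gaussian channel. It may be useful in other Gaussian networks where an output must have maximal entropy.

## Appendix A. Proof of Lemma 1

We use four standard facts about random vectors $A,A'\in\mathbb R^d$ with finite second moments. They also hold conditionally, by averaging.

1. If $J(A)<\infty$, then $h(A')\le h(A)+\sqrt{J(A)}\,\mathcal W_2(A,A')$. This is the HWI inequality [20] with a flat reference measure. Since $J(A+Z)\le d$, it implies
$$
|h(A+Z)-h(A'+Z)|\le\sqrt{d\,\mathsf E|A-A'|^2}. \tag{10}
$$
Continuity estimates of this kind were introduced for interference channels in [21].
2. The derivative of $h(A+\sqrt sZ)$ in $s$ is $J(A+\sqrt sZ)/2$, and it is nonincreasing in $s$ [22].
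3. For every $v>0$, $2h(A)\ge d\log v+d-vJ(A)$. This follows from Stam's inequality $2h(A)\ge-d\log(J(A)/d)$ [22].
4. $\operatorname{mmse}(A|A+Z)=d-J(A+Z)$ [23].

Fix $t$ and $k$, and take a sequence as in the lemma. We omit its index and pass to subsequences freely. The symbols $\lesssim$ and $\simeq$ denote inequality and equality up to additive terms that vanish along the sequence.

### Step 1: The inputs become Gaussian

Since $D\to0$, Pinsker's inequality shows that $Y_1$ converges in law to $\mathrm N(0,s_1I)$. The maximum entropy bound shows that $\mathsf E|Y_1|^2\to ks_1$.

The inputs therefore have bounded second moments, and along a subsequence they converge in law. Their limits are independent and centered, and adding both to $Z$ gives a Gaussian vector. Cramér's theorem [14] states that independent summands of a Gaussian variable are Gaussian, possibly degenerate. Applying it to all linear functionals, we obtain
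$$
W\to\mathrm N(0,\Sigma),\qquad X\to\mathrm N(0,(P_1+P_2)I-\Sigma)
$$
for some $0\preceq\Sigma\preceq(P_1+P_2)I$.

By Fatou's lemma and the convergence of $\mathsf E|Y_1|^2$, both second moments converge to those of the limits. Thus the convergence holds in $\mathcal W_2$, and $|X|^2$ and $|W|^2$ are uniformly integrable. Put
$$
\rho=\|\Sigma/P_2-I\|_{\rm F},\qquad \omega=\operatorname{tr}\Sigma-kP_2 .
$$

### Step 2: The private signals become orthogonal

Let $\Gamma_X$ and $\Gamma_W$ be subsequential limits of $\mathsf E\operatorname{Cov}(X|U)$ and $\mathsf E\operatorname{Cov}(W|V)$. We claim that $\operatorname{tr}(\Gamma_X\Gamma_W)=0$.

Given $(U,V,Y_2)$, draw a conditionally independent copy $(\tilde X,\tilde W)$ of $(X,W)$. Let $\mathsf P$ be the law of $(U,V,X,W,\tilde X,\tilde W)$, and let $\mathsf P'$ be the law obtained by exchanging $W$ and $\tilde W$.

Consider also the law obtained by drawing all four vectors independently from their posteriors given $(U,V,Y_2)$. It is invariant under the exchange, and the relative entropy of $\mathsf P$ with respect to it is at most $2\delta$. By Pinsker's inequality, the total variation distance between $\mathsf P$ and $\mathsf P'$ tends to zero.

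Let $\mathsf P_0$ be the law under which the four vectors are drawn independently from their priors given $(U,V)$. Write $\Delta X=X-\tilde X$ and $\Delta W=W-\tilde W$, and let $\phi$ be the standard Gaussian density. Then
$$
\frac{d\mathsf P}{d\mathsf P_0}
=\int\frac{\phi(y-bX-W)\,\phi(y-b\tilde X-\tilde W)}{p_{Y_2|U,V}(y|U,V)}\,dy
\ge e^{-|b\Delta X+\Delta W|^2/4},
$$
by the Cauchy–Schwarz inequality. The exchange multiplies the integrand by $e^{b\langle\Delta X,\Delta W\rangle}$. Hence
$$
\mathsf E_0\Big[e^{-|b\Delta X+\Delta W|^2/4}\,\big|e^{b\langle\Delta X,\Delta W\rangle}-1\big|\Big]\to0 .
$$

Since $\Delta X$ and $\Delta W$ are tight, $\langle\Delta X,\Delta W\rangle\to0$ in $\mathsf P_0$-probability. Under $\mathsf P_0$, the variables $|\Delta X|^2$ and $|\Delta W|^2$ are independent and uniformly integrable, so their product is uniformly integrable. Therefore
$$
4\operatorname{tr}(\Gamma_X\Gamma_W)=\lim\mathsf E_0\langle\Delta X,\Delta W\rangle^2=0 .
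$$

Let $d$ be the rank of $\Gamma_W$. Use the subscripts $\parallel$ and $\perp$ for projections onto its range and its kernel. The claim implies
$$
\mathsf E\big|X_\parallel-\mathsf E[X_\parallel|U]\big|^2\to0,\qquad
\mathsf E\big|W_\perp-\mathsf E[W_\perp|V]\big|^2\to0 . \tag{11}
$$

### Step 3: Entropy estimates

Define
$$
B=X_\perp+Z_\perp/b,\qquad J_X=J(B|U),\qquad J_W=J(aW_\parallel+Z_\parallel|V).
$$
Both Fisher informations lie in $[0,k]$. By (3), (11), and Fact 4,
$$
G/\ell\le\operatorname{mmse}(W|aW+Z,V)\lesssim d-J_W . \tag{12}
$$

By (10), inside the entropies we may replace $a$ by $1$ and the two projections in (11) by their conditional means. This gives
$$
\begin{aligned}
h(Y_1|U,V)&\simeq h(W_\parallel+Z_\parallel|V)+h(X_\perp+Z_\perp|U),\\
h(Y_2|U,V)&\simeq h(W_\parallel+Z_\parallel|V)+h(B|U)-(k-d)L/2,\\
h(Y_1|U)&\lesssim h(W_\parallel+Z_\parallel)+h(B+W_\perp|U).
\end{aligned}\tag{13}
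$$
The last line also uses subadditivity and the fact that adding independent noise increases entropy. Facts 2 and 3 give
$$
\begin{aligned}
2h(X_\perp+Z_\perp|U)&\le2h(B|U)-NJ_X,\\
-2h(W_\parallel+Z_\parallel|V)&\lesssim-d\log v-d+vJ_W .
\end{aligned}\tag{14}
$$

The next estimate is where Cramér's theorem enters. By Step 1,
$$
\mathcal W_2(W,\sqrt{P_2}Z')^2\to\operatorname{tr}\big[(\Sigma^{1/2}-\sqrt{P_2}I)^2\big]\le P_2\rho^2 .
$$
Apply Fact 1, conditionally on $U$, with $A=B+\sqrt{P_2}Z'_\perp$ and $A'=B+W_\perp$. Together with Fact 2, this yields
$$
2h(B+W_\perp|U)\lesssim2h(B|U)+P_2J_X+2\rho\sqrt{P_2J_X}. \tag{15}
$$

For the remaining terms we use the maximum entropy bound in the form $2h(A)\le j\log s+\mathsf E|A|^2/s-j$, valid for $A\in\mathbb R^j$ and $s>0$. Note that
$$
\operatorname{tr}\Gamma_W\le\lim\mathsf E|W_\parallel|^2\le P_2(d+\sqrt d\,\rho),\qquad 2h(Y_1)\to k\log s_1 .
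$$
Taking $s=P_2$ and $s=b^2s_1$, respectively, we get
$$
\begin{aligned}
2h(W_\parallel+Z_\parallel)&\lesssim d\log P_2+\sqrt d\,\rho+d/P_2,\\
2h(Y_2|V)-2h(Y_1)&\lesssim-kL+\frac{kN-kP_2-\omega+b^{-2}P_2(d+\sqrt d\,\rho)}{s_1}.
\end{aligned}\tag{16}
$$

Finally, the covariance of $Y_2$ converges to $s_2I+(1-b^2)(\Sigma-P_2I)$. Its eigenvalues have the form $s_2(1+z)$ with $-1<z\le N$. On this range, $\log(1+z)\le z-b^4z^2/2$. Since $s_2\le P_1$ for large $t$,
$$
2h(Y_2)\lesssim k\log s_2+\frac{(1-b^2)\omega}{s_2}-c_bt^{-6}\rho^2,\qquad c_b=\frac{b^4(1-b^2)^2}{2}. \tag{17}
$$

### Step 4: Combining the estimates

From (2), (13), (14), and (17),
$$
2(T_2-T_1)\lesssim L(k\tau_0-d)-NJ_X-c_bt^{-6}\rho^2+\frac{(1-b^2)\omega}{s_2}. \tag{18}
$$

Let $\theta=t^{-1/2}$. We have
$$
2\rho\sqrt{P_2J_X}\le\theta P_2J_X+\rho^2/\theta,\qquad 2\sqrt d\,\rho\le\theta d+\rho^2/\theta .
$$
For large $t$, depending only on $b$, we also have
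$$
\frac1{P_2}+\frac{P_2}{b^2s_1}\le\theta<\frac12,\qquad \frac{P_2-N}{s_1}\ge(1-\theta)\frac{P_2}{P_1}.
$$
Since $\log(P_2/v)=L-\Lambda$, relations (2) and (13)–(16) give
$$
\begin{aligned}
2(T_3-T_1)\lesssim{}&-(1+\Lambda-2\theta)d+vJ_W+(1+\theta)P_2J_X\\
&-(1-\theta)\frac{kP_2}{P_1}+\frac{2\rho^2}{\theta}-\frac{\omega}{s_1}.
\end{aligned}\tag{19}
$$

Choose
$$
u=\frac N{(1+\theta)P_2},\qquad
w=\frac1{L+u(1+\Lambda-2\theta)},\qquad
\xi=w\Big(\frac{1-b^2}{s_2}-\frac u{s_1}\Big),
$$
and substitute (12), (18), and (19) into $F$.

- The terms in $d$, $J_X$, and $\omega$ cancel.
- The coefficient of $J_W$ is $wuv-1$. It is negative because $uv=L/(1+\theta)$.
- The coefficient of $\rho^2$ is $w(2u/\theta-c_bt^{-6})$. It is negative for large $t$ because $u/\theta=O(t^{-13/2})$.

Hence $\limsup F\le k\sigma_0$, where
$$
\sigma_0=w\Big(L\tau_0-u(1-\theta)\frac{P_2}{P_1}\Big)
=\tau_0-wu\Big[(1+\Lambda-2\theta)\tau_0+(1-\theta)\frac{P_2}{P_1}\Big].
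$$
Since $wu=(\gamma+o(1))/P_2$, equation (1) gives (5). None of the requirements on $t$ involves $k$. ∎

## Appendix B. Proof of Lemma 2

By scaling, it suffices to construct $\nu(1,\varepsilon)$ for small $|\varepsilon|$. For $c\in[-1,1]$, the equation $r^2(1+2\varepsilon rc)=1$ has a unique root $r=r(c,\varepsilon)$ in $(0,2)$. This root is analytic in both variables, and
$$
r=1-\varepsilon c+\tfrac52\varepsilon^2c^2+O(\varepsilon^3).
$$
Let $f(z)=1/z+z+\varepsilon z^2$, and let
$$
\Omega=\{z:\operatorname{Im}z<0,\ |z|<r(\cos\arg z,\varepsilon)\}.
$$
We have
$$
\operatorname{Im}f(z)=(-\operatorname{Im}z)\big(|z|^{-2}-1-2\varepsilon\operatorname{Re}z\big).
$$
This is positive on $\Omega$ and vanishes on $\partial\Omega\setminus\{0\}$, while $f$ has a pole at $0$. So $f$ is a proper holomorphic map from $\Omega$ onto the upper half-plane. It has degree one, since every sufficiently large value has only one preimage in $|z|<2$.

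The inverse $g$ maps the upper half-plane into the lower half-plane and satisfies $\zeta g(\zeta)\to1$ at infinity. It is therefore the Cauchy transform of a probability law. This law has R-transform $z+\varepsilon z^2$, and hence mean zero and variance one.

By Stieltjes inversion, the law is supported on the image of the curved part of $\partial\Omega$. That image is parametrized by
$$
\begin{aligned}
y(c)&=(r+1/r)c+\varepsilon r^2(2c^2-1)\\
&=2c+\varepsilon(2c^2-1)+\varepsilon^2(2c-3c^3)+O(\varepsilon^3),
\end{aligned}
$$
which is increasing in $c$ for small $|\varepsilon|$. The density is $p(y(c))=r\sqrt{1-c^2}/\pi$.

Let $\Phi$ be the free Fisher information,
$$
\Phi(\varepsilon)=\frac{4\pi^2}3\int p(y)^3\,dy=\frac4{3\pi}\int_{-1}^1r^3y'(c)(1-c^2)^{3/2}\,dc .
$$
It is analytic, and it is even because reflection changes the sign of $\varepsilon$. The expansions above give
$$
r^3y'(c)=2-2\varepsilon c+2\varepsilon^2+O(\varepsilon^3).
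$$
Hence $\Phi(\varepsilon)=1+\varepsilon^2+O(\varepsilon^4)$.

Put $\Psi(\varepsilon)=-\chi(\nu(1,\varepsilon))$. The first formula in (7) follows by scaling. The densities and their supports are uniformly bounded and vary continuously, so $\Psi$ is continuous and $\Psi(0)=0$.

Increasing $s$ amounts to free convolution with a semicircle law. Voiculescu's free de Bruijn identity [17] states that, along this flow, the derivative of $\chi$ with respect to the added variance is $(2\pi^2/3)\int p^3$. This is the second formula in (7).

Differentiating the first formula and comparing gives $\Phi(\varepsilon)=1+3\varepsilon\Psi'(\varepsilon)$. In particular, $\Psi$ is even and analytic. ∎

## Appendix C. Proof of Lemma 4

Let $\nu$ be the law in the statement and $s$ its variance. We use two theorems of Voiculescu.

The first is asymptotic freeness [16], [19, Ch. 4]. Consider independent Haar conjugates of uniformly bounded matrices with convergent eigenvalue distributions, together with an independent normalized matrix from the Gaussian unitary ensemble. The eigenvalue moments of their sum converge in probability to those of the free convolution of the individual limits. Thus the moments of the spectrum of $Y$ converge in probability to those of $\nu$. For a sufficiently large $R$, we also have $\|Y\|_{\rm op}\le R\sqrt m$ with probability tending to one.

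The second is the microstate formula for free entropy [18], [19, Sec. 5.6]. Suppose that $\nu$ is supported in $(-R,R)$. Let $\mathcal M(m,j,\eta)$ be the set of Hermitian matrices with operator norm at most $R\sqrt m$ whose spectra have their first $j$ moments within $\eta$ of those of $\nu$. Let $\hat Y$ be uniformly distributed on this set. Then both
$$
\liminf_{m\to\infty}\frac{h(\hat Y)}n\qquad\text{and}\qquad\limsup_{m\to\infty}\frac{h(\hat Y)}n
$$
converge to $\chi(\nu)$ as $j\to\infty$ and $\eta\to0$.

*Upper bound.* The probability $\pi_m$ that $Y\notin\mathcal M(m,j,\eta)$ tends to zero. Conditioning on this event and its complement, and using $\mathsf E|Y|^2=ns$, we get
$$
h(Y)\le\log2+(1-\pi_m)h(\hat Y)+\frac{n\pi_m}2\log\frac s{\pi_m}.
$$
Hence $\limsup h(Y)/n\le\chi(\nu)$.

*Lower bound.* Both $Y$ and $\hat Y$ are unitarily invariant. We can therefore couple them by giving them the same Haar-distributed eigenbasis and ordering their eigenvalues in the same way. Writing $\nu_Y$ and $\nu_{\hat Y}$ for their spectra, we obtain
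$$
\frac1n\mathsf E|Y-\hat Y|^2=\mathsf E\,\mathcal W_2(\nu_Y,\nu_{\hat Y})^2
\le2\,\mathsf E\,\mathcal W_2(\nu_Y,\nu)^2+2\,\mathsf E\,\mathcal W_2(\nu_{\hat Y},\nu)^2 .
$$
The first term tends to zero as $m\to\infty$, by convergence of moments and uniform integrability of $|Y|^2/n$. The second tends to zero uniformly in $m$ as $j\to\infty$ and $\eta\to0$, because laws on $[-R,R]$ are determined by their moments.

Since $J(Y)\le n$, Fact 1 of Appendix A gives
$$
\frac{h(Y)}n\ge\frac{h(\hat Y)}n-\Big(\frac1n\mathsf E|Y-\hat Y|^2\Big)^{1/2}.
$$
Hence $\liminf h(Y)/n\ge\chi(\nu)$. ∎

## References

[1] L. Wang, Y.-H. Kim, C.-Y. Chen, H. Park, and E. Şaşoğlu, "Sliding-window superposition coding: Two-user interference channels," arXiv:1701.02345, 2017.

[2] T. S. Han and K. Kobayashi, "A new achievable rate region for the interference channel," *IEEE Trans. Inf. Theory*, vol. 27, pp. 49–60, 1981.

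[3] H.-F. Chong, M. Motani, H. K. Garg, and H. El Gamal, "On the Han–Kobayashi region for the interference channel," *IEEE Trans. Inf. Theory*, vol. 54, pp. 3188–3195, 2008.

[4] A. El Gamal and Y.-H. Kim, *Network Information Theory*. Cambridge University Press, 2011.

[5] R. Etkin, D. N. C. Tse, and H. Wang, "Gaussian interference channel capacity to within one bit," *IEEE Trans. Inf. Theory*, vol. 54, pp. 5534–5562, 2008.

[6] B. Bandemer, A. El Gamal, and Y.-H. Kim, "Optimal achievable rates for interference networks with random codes," *IEEE Trans. Inf. Theory*, vol. 61, pp. 6536–6549, 2015.

[7] C. Nair, L. Xia, and M. Yazdanpanah, "Sub-optimality of Han–Kobayashi achievable region for interference channels," in *Proc. IEEE Int. Symp. Inf. Theory*, 2015.

[8] R. Ahlswede, "Multi-way communication channels," in *Proc. 2nd Int. Symp. Inf. Theory*, Tsahkadsor, 1971.

[9] C. Nair and D. Ng, "Invariance of the Han–Kobayashi region with respect to temporally-correlated Gaussian inputs," *IEEE Trans. Inf. Theory*, vol. 65, 2019.

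[10] E. Abbe and L. Zheng, "A coordinate system for Gaussian networks," *IEEE Trans. Inf. Theory*, vol. 58, 2012.

[11] J. Liu, "Stability of the Gaussian stationary point in the Han–Kobayashi region for Z-interference channels," arXiv:2209.00163, 2022.

[12] R. Wydaeghe, "A counterexample to the conjectured optimality of Gaussian Han–Kobayashi coding," arXiv:2612.24778, 2026.

[13] "The uncomputability of Gaussian network capacity," preprint, arXiv:2612.51166.

[14] H. Cramér, "Über eine Eigenschaft der normalen Verteilungsfunktion," *Math. Z.*, vol. 41, pp. 405–414, 1936.

[15] H. Bercovici and D. Voiculescu, "Superconvergence to the central limit and failure of the Cramér theorem for free random variables," *Probab. Theory Related Fields*, vol. 103, pp. 215–222, 1995.

[16] D. Voiculescu, "Limit laws for random matrices and free products," *Invent. Math.*, vol. 104, pp. 201–220, 1991.

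[17] D. Voiculescu, "The analogues of entropy and of Fisher's information measure in free probability theory, I," *Comm. Math. Phys.*, vol. 155, pp. 71–92, 1993.

[18] D. Voiculescu, "The analogues of entropy and of Fisher's information measure in free probability theory, II," *Invent. Math.*, vol. 118, pp. 411–440, 1994.

[19] F. Hiai and D. Petz, *The Semicircle Law, Free Random Variables and Entropy*. American Mathematical Society, 2000.

[20] F. Otto and C. Villani, "Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality," *J. Funct. Anal.*, vol. 173, pp. 361–400, 2000.

[21] Y. Polyanskiy and Y. Wu, "Wasserstein continuity of entropy and outer bounds for interference channels," *IEEE Trans. Inf. Theory*, vol. 62, pp. 3992–4002, 2016.

[22] A. J. Stam, "Some inequalities satisfied by the quantities of information of Fisher and Shannon," *Inf. Control*, vol. 2, pp. 101–112, 1959.

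[23] D. Guo, S. Shamai, and S. Verdú, "Mutual information and minimum mean-square error in Gaussian channels," *IEEE Trans. Inf. Theory*, vol. 51, pp. 1261–1282, 2005.
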